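# POINCARÉ INEQUALITIES ON THE BOUNDARY AND QUASI-ISOMETRIC RIGIDITY OF HYPERBOLIC GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $\Gamma$ be a hyperbolic group whose boundary is Ahlfors regular of dimension $Q>1$ and admits a weak $(1,1)$-Poincaré inequality (the exponent $\min(2,Q)$ is enough). We shall prove that $\Gamma$ acts geometrically either on a real or complex hyperbolic space, or on a space all of whose quasi-isometries are at bounded distance from isometries. If the boundary is only a Loewner space, we shall prove that $\Gamma$, up to a finite kernel, has finite index in its quasi-isometry group or is a lattice in a non-discrete group of homeomorphisms of its boundary.

2020 *Mathematics Subject Classification*. Primary: 20F67, 30L10.

## 1. INTRODUCTION

Pansu [17] proved that every quasi-isometry of a quaternionic or octonionic hyperbolic space is at bounded distance from an isometry. Bourdon and Pajot discovered Poincaré inequalities on the boundaries of right-angled Fuchsian buildings [4] and deduced the same rigidity for these buildings [5]. Xie [23] extended it to all Fuchsian buildings. In each of these proofs, analysis on the boundary gives the regularity of the boundary map, and rigidity then comes from an explicit model: the algebra of a Carnot group, or apartments and walls. We shall show that the Poincaré inequality alone forces rigidity.

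Let $\Gamma$ be a hyperbolic group. The conformal gauge of $\partial\Gamma$ is the set of metrics quasisymmetric to a visual metric. Such a metric is $Q$-regular if its Hausdorff $Q$-measure $\mu$ gives mass comparable to $r^Q$ to balls of radius $r\le\operatorname{diam}\partial\Gamma$. It admits a weak $(1,\alpha)$-Poincaré inequality if

$$(1)\qquad \frac1{\mu(B)}\int_B|\phi-\phi_B|\,d\mu\le C\operatorname{diam}B\left(\frac1{\mu(CB)}\int_{CB}\rho^\alpha d\mu\right)^{1/\alpha}$$

for all balls $B$, continuous functions $\phi$ and upper gradients $\rho$ of $\phi$. Here $\phi_B$ is the mean of $\phi$ on $B$. We say that $\partial\Gamma$ is *Loewner* if its gauge contains a $Q$-regular metric, $Q>1$, which satisfies (1) with $\alpha=Q$ (see [11]). By Bonk and Kleiner [3], this holds as soon as the Ahlfors regular conformal dimension is attained and exceeds 1. An action is *geometric* if it is isometric, proper and cocompact.

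Our results are the following.

**Theorem 1.** *Let $\Gamma$ be a hyperbolic group. Suppose that the gauge of $\partial\Gamma$ contains a $Q$-regular metric, $Q>1$, which satisfies (1) with $\alpha=\min(2,Q)$. Then $\Gamma$ acts geometrically on a space $X$ such that*

*- either $X$ is a real or complex hyperbolic space;*

*- or every quasi-isometry of $X$ is at bounded distance from an isometry.*

*In the second case $X$ is a quaternionic or octonionic hyperbolic space, or a locally finite graph.*

*Remarks.* (i) By Hölder's inequality, the hypothesis follows from (1) with $\alpha=1$, which is the inequality proved in [4].

(ii) Real and complex hyperbolic spaces are true exceptions, since their boundaries carry infinite dimensional families of quasiconformal diffeomorphisms.

**Theorem 2.** *Let $\Gamma$ be a hyperbolic group with Loewner boundary, and let $\bar\Gamma$ be its image in the quasi-isometry group $\mathrm{QI}(\Gamma)$. Then either $\bar\Gamma$ has finite index in $\mathrm{QI}(\Gamma)$, or it is a cocompact lattice in a non-discrete locally compact group of homeomorphisms of $\partial\Gamma$.*

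**Corollary 3.** *a) In Theorem 1, every finitely generated group quasi-isometric to $\Gamma$ acts geometrically on the same space $X$.*

*b) If $\partial\Gamma$ is Loewner and homeomorphic to a sphere, then $\Gamma$ acts geometrically on a rank one symmetric space, or $\bar\Gamma$ has finite index in $\mathrm{QI}(\Gamma)$.*

Part b) uses the Hilbert–Smith conjecture for the sphere in question. This is classical in dimension 2 and due to Pardon [18] in dimension 3. In higher dimensions we rely on the recent preprint [16], which is used nowhere else.

The closest earlier work is that of Kleiner [14]. He transplanted the invariant conformal structures of Sullivan and Tukia [21] to Cheeger's cotangent bundle [7], and obtained a Mostow type theorem for Loewner groups. That theorem concerns equivariant maps. We use the same framework for arbitrary maps. The difficulty lies in the case where the bundle has rank at least two, so that a derivative need not be conformal.

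Two limitations should be stated. We construct no new Loewner boundary. We also leave open whether Theorem 1 holds with $\alpha=Q$ when $Q>2$; the only missing case is that of lattices in non-discrete totally disconnected groups.

Here is the idea of the proof. The conformal group $G$ of $\partial\Gamma$ is a Lie group or is totally disconnected. In the second case, a map of small dilatation is conformal. If a non-conformal map exists, we blow it up to obtain "linear" maps. When $G$ is discrete, a Grötzsch type inequality shows that two nearby linear maps coincide on an open set, and a counting argument gives a contradiction. When $G$ is not discrete, we prove a unique continuation theorem and a doubling inequality for linear coordinates. These exclude small subgroups of $G$.

Sections 2 and 3 introduce the conformal group and the linear coordinates. Theorem 2 is proved in section 4, and Theorem 1 in section 5.

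## 2. THE CONFORMAL GROUP OF $\partial\Gamma$

From now on $Z=\partial\Gamma$ carries a $Q$-regular metric $\delta_Z$, $Q>1$, satisfying (1) with $\alpha=Q$. Such a space is quasiconvex, so we may assume that it is geodesic.

Let $\mathcal Q$ be the group of quasimöbius homeomorphisms of $Z$, with the topology of uniform convergence. It is identified with $\mathrm{QI}(\Gamma)$ (see [19]). A subset of $\mathcal Q$ is *uniform* if its elements have a common distortion function. We replace $\Gamma$ by $\bar\Gamma$; the kernel is finite. Then $\Gamma$ is uniform, acts minimally on $Z$, and acts properly and cocompactly on distinct triples. A uniform sequence which keeps some triple in a compact set of triples subconverges [22]. Hence every uniform sequence subconverges after left multiplication by elements of $\Gamma$.

We shall use the following known results.

**(A)** ([7], [9]) A complete doubling space satisfying (1) with $\alpha>1$ has a measurable normed cotangent bundle and a differential $d$ on $W^{1,\alpha}$. The product and chain rules hold, $d\phi=0$ a.e. on each level set of $\phi$, and $|d\phi|$ is the minimal weak upper gradient. Almost all of the space is covered by countably many sets on each of which the bundle has a basis of differentials of Lipschitz functions. The rank is at most the Hausdorff dimension. The space $W^{1,\alpha}$ is reflexive and Lipschitz functions are dense in it. Inequality (1) passes to pointed measured Gromov–Hausdorff limits, with uniform constants.

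**(B)** ([11], [12], [13]) A quasisymmetric homeomorphism $f$ between complete $Q$-regular spaces satisfying (1) with $\alpha=Q$ preserves null sets and $W^{1,Q}_{loc}$. Its Jacobian $J_f$ is an $A_\infty$ weight, and $|d(\phi\circ f)|^Q$ is comparable a.e. to $J_f\,|d\phi|^Q\circ f$. These statements are local and quantitative.

**(C)** ([1], [12]) Conversely, for each $K$, the maps $f\in\mathcal Q$ satisfying $|d(\phi\circ f)|^Q\le KJ_f\,|d\phi|^Q\circ f$ for all $\phi$ form a uniform set.

**(D)** ([15], [6]) A non-amenable hyperbolic locally compact group which acts faithfully on its boundary either acts geometrically on a rank one symmetric space or is totally disconnected.

The action of $\Gamma$ on $(Z,\mu)$ is ergodic. Indeed, expand small balls around a density point of an invariant set by elements of $\Gamma$. By the $A_\infty$ property the set has full measure in some ball, hence in $Z$.

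Applying (B) to rational combinations of coordinates, we obtain for $f\in\mathcal Q$ linear isomorphisms $D_f(z):T^*_{f(z)}\to T^*_z$ such that

$$d(\phi\circ f)=J_f^{1/Q}\,D_f(d\phi\circ f),\qquad D_{fg}=D_g\,(D_f\circ g).$$

By ergodicity the rank $n\le Q$ of $T^*Z$ is constant.

A *conformal structure* is a measurable inner product on $T^*Z$ whose norm is uniformly comparable to the given one. Once it is chosen, all norms refer to it, and we put

$$\sigma_f=D_fD_f^t,\qquad \ell_f=\log\max(\|D_f\|,\|D_f^{-1}\|),\qquad \ell(f)=\operatorname{ess\,sup}\ell_f .$$

We call $f$ *conformal* on a set if $\ell_f=0$ a.e. there. Thus $\sigma_f=\sigma_{f'}$ on a set $U$ if and only if $f'f^{-1}$ is conformal on $fU$.

**Lemma 4.** *Let $f_j\to f$ be a uniform sequence with $\mu\{\ell_{f_j}>\varepsilon\}\to0$. Then $\ell(f)\le\varepsilon$.*

*Proof.* Let $\phi$ be Lipschitz and let $\chi\ge0$ be continuous. The $J_{f_j}$ are uniformly integrable by (B). So lower semicontinuity gives

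$$\int\chi|d(\phi\circ f)|^Qd\mu\le\liminf\int\chi|d(\phi\circ f_j)|^Qd\mu\le e^{Q\varepsilon}\int(\chi\circ f^{-1})|d\phi|^Qd\mu .$$

Hence $\|D_f\|\le e^\varepsilon$. The same argument applies to the inverses. $\square$

**Lemma 5.** *There is a conformal structure whose group $G$ of conformal maps contains $\Gamma$ and is a maximal uniform subgroup of $\mathcal Q$.*

*Proof.* Every uniform group $H$ preserves a conformal structure. As in [21], take pointwise the circumcenter of the orbit of one structure under a countable dense subgroup, and then apply Lemma 4.

Suppose $H\supset\Gamma$. The $H$-invariant measurable fields of symmetric bilinear forms make up a finite dimensional space, because the pointwise scalar product of two of them is constant by ergodicity. Choose $H$ minimizing this dimension, and choose an $H$-invariant structure. Its conformal group $G$ is uniform by (C). A uniform group containing $G$ has the same invariant fields as $H$, so it equals $G$. $\square$

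We fix this structure. The group $G$ is closed by Lemma 4 and acts properly on triples. It is therefore locally compact, with $\Gamma$ as a cocompact lattice, and (D) applies. If $G$ acts geometrically on a rank one symmetric space, then by maximality it is the full isometry group. Theorem 2 is then clear, and Theorem 1 follows from [17].

**We assume henceforth that $G$ is totally disconnected.** Then $G$ acts geometrically and vertex transitively on a connected locally finite graph $X$. It remains to prove that $\mathcal Q=G$, first when $G$ is discrete, and then under the hypothesis of Theorem 1. We start with a local-to-global argument of a familiar kind (compare [20]).

**Lemma 6.** *There is $\varepsilon_0>0$ such that $\ell(f)\le\varepsilon_0$ implies $f\in G$.*

*Proof.* Choose $R$ such that filling the loops of length at most $R$ makes $X$ simply connected. Let $o$ be a vertex. Its stabilizer $U$ is open, and the set $S$ of elements moving $o$ by at most $R$ is compact.

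Let $\ell(f)$ be small. By compactness and Lemma 4, for each $g\in G$ there is $\theta(g)\in G$ such that $e_g=\theta(g)^{-1}fg$ is close to the identity, uniformly in $g$. For $s\in S$, the element

$$\theta(gs)^{-1}\theta(g)s=e_{gs}\,s^{-1}e_g^{-1}s$$

of $G$ is then close to the identity, so it lies in $U$. Thus $F(go)=\theta(g)o$ is well defined, and it agrees with $\theta(g)g^{-1}$ on the $R$-ball around $go$.

So $F$ is a covering of the filled complex, hence an automorphism of $X$. Its boundary map is $f$, since the $e_g$ form a precompact set. Finally, $\mathrm{Aut}(X)$ acts on $Z$ as a uniform group containing $G$, so $f\in G$ by maximality. $\square$

## 3. LINEAR CHARTS

A *tangent* with pole $p\in Z$ is a triple $(Y,\delta,\nu)$, where $Y=Z\setminus\{p\}$, $\delta$ is a proper metric on $Y$, and

$$\delta=\lim r_j^{-1}g_j^*\delta_Z,\qquad \nu=\lim r_j^{-Q}g_j^*\mu$$

for some $g_j\in G$ and $r_j\to0$. Metrics converge locally uniformly and measures converge weakly. Tangents are geodesic, $Q$-regular and quasimöbius to $\delta_Z$, and they satisfy the same Poincaré inequalities as $Z$. All constants are independent of the tangent. The class of tangents is stable under rescaling, under pull-back by $G$, and under limits.

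We shall often use the following standard compactness property (see [2]). Consider a sequence of tangents with poles $p_j$, base points $x_j$, and points $y_j$ at distance 1 from $x_j$. If the triples $(p_j,x_j,y_j)$ stay in a compact set of distinct triples, a subsequence converges to a tangent. This can always be arranged by pulling back by elements of $\Gamma$, which we call *normalizing* at $x_j$. The same holds for the spaces $(Z,\delta_Z/r_j)$, with $p_j$ a point far from $x_j$. By (B), along a convergent sequence the measures $\nu_j$ and $\mu$ are uniformly absolutely continuous with respect to each other on compact subsets of $Y$.

Write $\nu=\lambda^Q\mu$. A *chart* on a tangent is a continuous map $u:Y\to\mathbb R^n$ in $W^{1,Q}_{loc}$ such that the forms $du_i/\lambda$ are orthonormal a.e. and each $u_i$ is $Q$-harmonic. We call $(du_i/\lambda)$ the *frame* of $u$.

Define $\nabla\phi=(\partial_1\phi,\dots,\partial_n\phi)$ by $d\phi=\sum\partial_i\phi\,du_i$. Then $|\nabla\phi|^Q\nu=|d\phi|^Q\mu$, and harmonicity means that

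$$(2)\qquad\int\partial_i\chi\,d\nu=0$$

for all $\chi\in W^{1,Q}$ with compact support in $Y$. By (B), $|\nabla\phi|$ is comparable to the minimal upper gradient for $\delta$. So the Lipschitz constant of a continuous $\phi$ is comparable to $\|\nabla\phi\|_\infty$. In particular, charts are uniformly Lipschitz. For a vector valued map $v$ we write $\nabla v$ for the matrix with entries $(\nabla v)_{ij}=\partial_jv_i$.

**Lemma 7.** *Let $\phi_j\to\phi$ locally uniformly on $Y$, with $\phi_j$ bounded in $W^{1,Q}_{loc}$. Suppose that $\int|d\phi_j|^{Q-2}\langle d\phi_j,d\psi_j\rangle\,d\mu\to0$ whenever the $\psi_j$ are bounded in $W^{1,Q}$ and supported in a fixed compact subset of $Y$. Then $\phi_j\to\phi$ in $W^{1,Q}_{loc}$, and $\phi$ is $Q$-harmonic.*

*Proof.* Take $\psi_j=\chi(\phi_j-\phi)$ with $\chi\ge0$ Lipschitz. Then

$$\int\chi|d\phi_j|^Q\le\int\chi|d\phi_j|^{Q-1}|d\phi|+o(1).$$

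Hölder's inequality and uniform convexity turn weak convergence into strong convergence. $\square$

Consequently, charts on a convergent sequence of tangents subconverge, up to additive constants, to a chart. The convergence is locally uniform and in $W^{1,Q}_{loc}$.

Let $b$ be a positive definite matrix and $a=b^{1/2}$. We say that $A\in\mathcal Q$ is *linear in $u$ with matrix $b$* if $u'=a\,u\circ A^{-1}$ is a chart on a tangent $(Y',\delta',A_*\nu)$. Then $D_A$ has matrix $a$ in the two frames, and $\sigma_A$ has matrix $b$. The map $A:Y\to Y'$ is $C\|a\|$-Lipschitz, and its inverse is Lipschitz. For $g\in G$, the map $Ag$ is linear in $u\circ g$ with the same matrix.

Two charts $u,v$ satisfy $\nabla v=\rho\,m$ a.e., where $\nabla$ refers to $u$, $\rho>0$ and $m\in O(n)$. Moreover,

$$(3)\qquad\text{if $A$ is linear in $v$ with matrix $b$, then $\sigma_A=m^tb\,m$ in the frame of $u$.}$$

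The next proposition adapts Cheeger's generalized linear functions [7] to the zooming method of Mostow and Tukia.

**Proposition 8.** *Let $(f_i)$ be a countable family in $\mathcal Q$. For a.e. $z$ and every orthonormal basis of $T_z^*$, there are a chart $u$ and maps $A_i$, all linear in $u$, whose matrices are those of the $\sigma_{f_i}(z)$ in this basis.*

*Proof.* Let $\omega$ be an $L^{Q/(Q-1)}$ section of $T^*Z$. We claim that for a.e. $z$,

$$(4)\qquad\sup\Big\{\int\langle\omega,d\psi\rangle\,d\mu:\ \operatorname{supp}\psi\subset B(z,r),\ \|d\psi\|_Q\le r\Big\}=o(r^Q).$$

Otherwise Vitali's theorem gives $c>0$ and finite families of disjoint, arbitrarily small balls with $\sum r_k^Q\ge c$, on each of which the supremum exceeds $cr_k^Q$. The sums $\psi$ of the corresponding functions are bounded in $W^{1,Q}$ and tend to 0 in $L^Q$, by (1). So $d\psi\to0$ weakly, while $\int\langle\omega,d\psi\rangle\ge c^2$. This proves (4).

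Let $f$ be one of the $f_i$ or the identity. Let $\phi$ be a rational combination of Lipschitz functions whose differentials form a basis at $z$. Put

$$q=\langle\sigma_f^{-1}d\phi,d\phi\rangle,\qquad\omega=q^{Q/2-1}\sigma_f^{-1}d\phi.$$

The energy measure $|d(\phi\circ f^{-1})|^Q\mu$ equals $f_*(q^{Q/2}\mu)$. The first variation of this energy in the direction $\psi$ is $Q\int\langle\omega,d(\psi\circ f)\rangle\,d\mu$. There are countably many choices. We take $z$ which, for all of them, satisfies (4) and is a Lebesgue point of $q^{Q/2}$ and $J_f$, with $J_f(z)>0$.

Let $r_j\to0$. Normalize $(Z,\delta_Z/r_j)$ at $z$ by elements $\gamma_j$, obtaining a tangent $(Y,\delta,\nu)$. Put $r_j'=J_f(z)^{1/Q}r_j$, which is comparable to $\operatorname{diam}fB(z,r_j)$, and normalize $(Z,\delta_Z/r_j')$ at $f(z)$ by elements $\gamma_j'$. Along a diagonal subsequence:

- the maps $A^j=\gamma_j'^{-1}f\gamma_j$ converge to a map $A$;
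- the second sequence of spaces converges to a tangent with measure $A_*\nu$;
- the functions $\phi^j=(\phi\circ\gamma_j-\phi(z))/r_j$ converge to a function $\phi^\infty$, which depends linearly on $\phi$.

By (4), Lemma 7 applies to $\phi^j\circ(A^j)^{-1}$. Hence $\phi^\infty\circ A^{-1}$ is $Q$-harmonic, with energy measure $q(z)^{Q/2}A_*\nu$. By continuity this also holds for real combinations $\phi$.

Choose $\phi_1,\dots,\phi_n$ whose differentials at $z$ form the given basis, and let $u_k=\phi_k^\infty$. By polarization, the case $f=\mathrm{id}$ shows that $u$ is a chart. The case $f=f_i$ gives the assertion on $A_i$. $\square$

**Lemma 9.** *a) If $\mathcal Q\ne G$, there are a chart $u$ and maps $A_i$ linear in $u$ whose matrices satisfy $\|b_i\|\to\infty$.*

*b) If the matrix of a linear map is scalar, it is the identity.*

*Proof.* a) By maximality, $\mathcal Q$ is not uniform. By (C) there are maps $f_i$ with $\|D_{f_i}\|>i$ on a set of positive measure. Proposition 8 replaces each of them by a map for which this holds almost everywhere. Apply it again to the whole family.

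b) Suppose that $D_A$ is a.e. $t$ times an isometry, with $t\neq1$. Passing to $A^{-1}$, we may assume $t<1$. By (C) the positive powers of $A$ form a uniform set. By (B) their inverses have bounded $\|D\|$, which is false. $\square$

In particular, $\mathcal Q\ne G$ implies $Q\ge n\ge2$.

## 4. PROOF OF THEOREM 2

In this section $G$ is discrete, so $\Gamma$ has finite index in $G$. For a ball $B$ of a tangent and $F\in\mathcal Q$, put $|F|_B=\sup_{x\in B}\delta(Fx,x)$.

**Lemma 10.** *a) There is $\eta\in(0,1/10)$ such that, for every $\kappa$, there are $R\ge1$ and $\varepsilon>0$ with the following property in every tangent. Suppose that $\ell(F)\le\kappa$, that $|F|_{B(x,r)}\le\eta r$, and that*

$$\nu\big(\{\ell_F>\varepsilon_0\}\cap B(x,Rt)\big)\le\varepsilon t^Q\quad\text{for all }t\le r.$$

*Then $F(x)=x$.*

*b) If $f\in\mathcal Q$ is conformal on a connected open set, it agrees there with an element of $G$.*

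*Proof.* An element of $G$ fixing an open set pointwise has conjugates converging to the identity, so it is trivial. It follows that, for some $\eta$, no $g\in G\setminus\{1\}$ satisfies $|g|_{B(x,r)}\le\eta r$ in any tangent. Indeed, after rescaling and normalizing, counterexamples with $\eta\to0$ would lie in a finite set, and one of them would fix a ball.

a) It suffices to show that the hypotheses, with $t=r$, give $|F|_{B(x,r)}\le\eta r/2$. One then iterates with the radii $r/2,r/4,\dots$. Take counterexamples with $R\to\infty$ and $\varepsilon\to0$, rescale to $r=1$, and normalize at $x$. The conjugated maps subconverge. The limit lies in $G$ by Lemmas 4 and 6, and it is the identity by the choice of $\eta$. This is a contradiction.

b) Let $x$ be a point of the open set, regarded as a point of some tangent. Rescale by $r_j\to0$ and normalize at $x$ by $\gamma_j$. For suitable $\gamma_j'$, the maps $\gamma_j'^{-1}f\gamma_j$ subconverge to some $g\in G$, by Lemma 4. For large $j$, part a) applies to $\gamma_jg^{-1}\gamma_j'^{-1}f$ at all points of $B(x,r_j)$. So $f$ agrees locally with elements of $G$. These elements coincide by connectedness. $\square$

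The next lemma is a local form of Grötzsch's principle that affine maps are uniquely extremal.

**Lemma 11.** *Let $A$ be linear in a chart $u$. There is $\eta_A>0$ with the following property. If $F=A^{-1}\gamma Ag$ with $\gamma,g\in\Gamma$, and if $|F|_{B(x,2)}\le\eta_A$, then $F$ is the identity on $B(x,1)$.*

*Proof.* Constants may depend on $A$. Note that $\ell(F)\le2\ell(A)$. Put

$$B_t=B(x,t),\qquad W=\{y:Fy\ne y\},\qquad M(t)=\nu(W\cap B_t),\qquad E=\{\ell_F>\varepsilon_0\}.$$

Let $H=\nabla(u\circ F)$ and $J=dF^*\nu/d\nu$, and let $|\cdot|$ denote the Hilbert–Schmidt norm. In the frames, $D_F=J^{-1/Q}H^t$ and $D_{AF}=J^{-1/Q}(aH)^t$. Since $AF=\gamma Ag$, the second matrix has the same singular values as $a$. Therefore

$$|aH|^Q=|a|^QJ.$$

By convexity, the function

$$\Psi=|aH|^Q-|a|^Q-Q|a|^{Q-2}\operatorname{tr}\big(b(H-I)\big)$$

is nonnegative. If it is small, then $H$ is close to $I$ and $J$ is close to 1. Hence $\Psi\ge c>0$ on $E$. For a Lipschitz cutoff $\chi\geq 0$ in $B_2$, (2) gives

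$$(5)\qquad\int\chi\Psi\,d\nu=|a|^Q\int(\chi\circ F^{-1}-\chi)\,d\nu+Q|a|^{Q-2}\sum_{i,j}b_{ij}\int(u_i\circ F-u_i)\,\partial_j\chi\,d\nu .$$

Both integrands on the right vanish outside $W$.

Let $t\le2$, $\Delta\ge|F|_{B_t}$ and $4R\Delta/\eta\le s<t$. Lemma 10 a), with $r=\Delta/\eta$, and Vitali's covering lemma give

$$M(t-s)\le C\nu(E\cap B_{t-3s/4}).$$

Apply (5) with $\chi$ equal to 1 on $B_{t-3s/4}$ and supported in $B_{t-s/2}$. We obtain

$$(6)\qquad M(t-s)\le C\,\frac\Delta s\,M(t).$$

Next we bound the displacement in terms of $M$. The map $F$ is quasimöbius and nearly fixes $B_2$, so it is quantitatively quasisymmetric on $B_2$. Let $s=C M(t)^{1/Q}$ with $C$ large. Then every ball of radius $s/4$ in $B_t$ contains a fixed point. So each $y\in B_{t-2s}$ is within $s/4$ of a fixed point $y'$, and there is another fixed point whose distance to $y'$ lies in $[s/2,2s]$. Quasisymmetry gives $|F|_{B_{t-2s}}\le Cs$. Together with (6), this yields

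$$M\big(t-C M(t)^{1/Q}\big)\le M(t)/2 .$$

By (6) we also have $M(7/4)\le C\eta_A$. Iterating from $t=7/4$, the total loss of radius is at most $C\eta_A^{1/Q}$. For $\eta_A$ small we get $M(1)=0$. Since $W$ is open, it misses $B_1$. $\square$

We can now prove that $\mathcal Q=G$. Suppose not, and take $u$, $A_i$, $b_i$ from Lemma 9. Choose $N$ such that $b_1,\dots,b_N$ span the same vector space as all the $b_i$.

For a unit vector $e$ and a constant $k$, (2) gives

$$\int\chi\,d\nu=-\int(e\cdot u-k)\,e\cdot\nabla\chi\,d\nu.$$

So $e\cdot u$ oscillates by more than some $c_1>0$ on every unit ball.

Let $\mathcal N$ be a maximal 10-separated subset of $Y$. For $y\in\mathcal N$, let $g_y\in\Gamma$ normalize $Y$ at $y$. For $i\le N$ choose $g_{y,i}\in\Gamma$ such that the maps $A_{y,i}=g_{y,i}^{-1}A_ig_y$ form a precompact family. By compactness, $\mathcal N$ splits into finitely many classes such that, for $x,y$ in the same class, the element $g=g_yg_x^{-1}$ has the following properties:

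- $gB(x,1)\subset B(y,2)$;
- $u\circ g-u$ oscillates by at most $c_1/4$ on $B(x,1)$;
- for $i\le N$, the map $F_i=g_xA_{x,i}^{-1}A_{y,i}g_x^{-1}=A_i^{-1}(g_{x,i}g_{y,i}^{-1})A_ig$ satisfies $|F_i|_{B(x,2)}\le\eta_{A_i}$.

Choose a class $\mathcal N_0$ of positive upper density. Fix $x\in\mathcal N_0$ and put $U=B(x,1)$. There is $\beta>0$ such that, for arbitrarily large $r$,

$$(7)\qquad\#\big(\mathcal N_0\cap B(x,r)\big)\ge\beta r^Q .$$

Let $y\in\mathcal N_0$ and write $\nabla(u\circ g)=\rho m$. Lemma 11 gives $\sigma_{A_ig}=\sigma_{A_i}$ on $U$ for $i\le N$. By (3) this says that $m^tb_im=b_i$ on $U$. This identity is linear in $b_i$, so it holds **for every $i$, on the same ball $U$.**

Let $A=A_i:Y\to Y'$ with $i$ arbitrary, and put $D=\|a\|$. The constants $c,C$ below do not depend on $i$. The map $AgA^{-1}$ is conformal on $AU$. By Lemma 10 b), it agrees there with some $h_y\in G$. The $h_y$ are distinct, since $h_yAU\subset AB(y,2)$.

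Let $e$ be a unit vector with $ae=De$, so that $e\cdot u'\circ A=D\,e\cdot u$. Choose three points of $U$ at which the values of $e\cdot u$ are $c_1/2$-separated, and let $\tau$ be their image under $A$. The chart $u'$ is uniformly Lipschitz and $A$ is $CD$-Lipschitz. So the triple $h_y\tau$ is $cD$-separated in $Y'$ and lies within distance $CD$ of $Ay$.

Consider the points $y\in\mathcal N_0$ for which $Ay$ lies in a given ball of radius $D$. A single element of $\Gamma$ carries all the corresponding triples $h_y\tau$ into a fixed compact set of triples. Since $G$ is discrete and acts properly on triples, there are at most $C$ such points.

Finally, $A$ preserves the measures and $A^{-1}$ is Lipschitz. Hence $AB(x,r)$ is covered by $C(r+r_i)^Q/D^Q$ balls of radius $D$, where $r_i$ does not depend on $r$. Letting $r\to\infty$ in (7), we get $\beta\le CD^{-Q}$. This is false for large $i$. Thus $\mathcal Q=G$, and Theorem 2 is proved. $\square$

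## 5. PROOF OF THEOREM 1

We now assume the hypothesis of Theorem 1 and suppose that $\mathcal Q\ne G$. We shall show that $G$ is discrete, which contradicts section 4.

By Lemma 9, $Q\ge n\ge2$. All tangents satisfy (1) with $\alpha=2$. They therefore satisfy the Sobolev inequality and the pointwise maximal function estimate for $W^{1,2}$, with uniform constants (see [10]).

**Lemma 12.** *There are a chart $u^0$, an orthogonal splitting $\mathbb R^n=V\oplus V'$ into nonzero subspaces, and $c_0>0$, with the following property. If $u=u^0\circ g$ and $v=u^0\circ g'$ with $g,g'\in G$, and if $\nabla v=\rho m$, then almost everywhere*

$$(8)\qquad mV=V\quad\text{or}\quad|m-I|\ge c_0 .$$

*Proof.* Let $\mathcal O$ be the $O(n)$-conjugacy class of a non-scalar matrix of a linear map. For a chart $u$, let $\mathcal B(u)\subset\mathcal O$ be the set of those matrices which are realized by maps linear in $u$. If $A,A'$ realize distinct matrices, Lemma 6 applied to $A'A^{-1}$ shows that these matrices are a definite distance apart. So $\#\mathcal B(u)$ is bounded. Choose $u^0$ maximizing it, and put $\mathcal B=\mathcal B(u^0)$.

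For $u,v$ as in the statement, $\mathcal B(u)=\mathcal B(v)=\mathcal B$. By (3) and Proposition 8, for a.e. $z$ some chart realizes all of $\mathcal B\cup m(z)^t\mathcal B\,m(z)$. So $m(z)$ permutes the finite set $\mathcal B$. If $m(z)$ is close to $I$, it fixes each element. Take for $V$ an eigenspace of one of them. $\square$

We call a pair of charts *admissible* if it satisfies (8). Let

$$\mathfrak h=\mathbb RI\oplus\mathfrak{so}(V)\oplus\mathfrak{so}(V').$$

The splitting will be used only through the following conservation laws.

**Lemma 13.** *Let $\theta$ be a unit vector of $V$ or $V'$, and let $\psi$ be a smooth function on $\mathbb R^n$. There is a smooth vector field $\Xi$ on $\mathbb R^n$ whose Jacobian matrix is everywhere orthogonal to $\mathfrak h$, and such that*

$$|\Xi(y)-\psi(y)\theta|\le C\sum_{k=1}^3|y|^k|D^k\psi(y)| .$$

*Proof.* Say $\theta\in V$. Put

$$\varphi(y)=\psi(y)\,\frac{(\theta\cdot y)\,|y_{V'}|^2}{2\dim V'},\qquad\Xi=\operatorname{grad}_V\Delta_{V'}\varphi-\operatorname{grad}_{V'}\Delta_V\varphi .$$

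The Jacobian matrix of $\Xi$ has trace zero and symmetric diagonal blocks. For $\psi=1$ we have $\Xi=\theta$. The estimate follows from Leibniz's rule. $\square$

**Proposition 14.** *If $(u,v)$ is admissible and the poles $p,p'$ of $u,v$ are distinct, then the set $E=\{u=v\}$ has measure zero.*

*Proof.* Let $w=v-u$ and $\partial'_j=\rho^{Q-1}\sum_km_{jk}\partial_k$. Equation (2) for $v$ says that $\int\partial_j'\chi\,d\nu=0$. Below, $\chi$ is a Lipschitz function with compact support in $Z\setminus\{p,p'\}$. The matrices $T_{ij}=(\partial_j'-\partial_j)w_i$ and $P_{ij}=(\partial_j'+\partial_j)w_i$ are

$$T=(\rho^Q+1)I-\rho m-\rho^{Q-1}m^t,\qquad P=(\rho^Q-1)I+\rho m-\rho^{Q-1}m^t .$$

For a unit vector $e$,

$$e\cdot Te=(\rho-1)(\rho^{Q-1}-1)+\tfrac12(\rho+\rho^{Q-1})|me-e|^2\ge0 .$$

Put $\tau=\operatorname{tr}T-\max_e e\cdot Te$. We claim that

$$(9)\qquad\operatorname{dist}(P,\mathfrak h)\le C\sqrt{\tau\operatorname{tr}T}.$$

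If $\rho\notin[1/2,2]$, then $|P|\le C\tau$ because $n\ge2$, and (9) follows. Suppose that $\rho\in[1/2,2]$. A skew matrix is controlled by its restriction to a hyperplane, so

$$|\rho-1|+|m-m^t|\le C\sqrt\tau,\qquad|m-I|\le C\sqrt{\operatorname{tr}T}.$$

If $mV=V$, then $\operatorname{dist}(P,\mathfrak h)\le C|\rho-1||m-I|$. Otherwise $|P|\le C\sqrt\tau$, and $\operatorname{tr}T\ge c$ by (8). This proves (9).

We now argue as in the monotonicity formula for stationary varifolds. Let $\chi\ge0$ and $N=(|w|^2+\varepsilon^2)^{1/2}$. The identity $\sum_j\int(\partial_j'-\partial_j)(\chi w_j/N)\,d\nu=0$ gives

$$\int\frac\chi N\Big(\operatorname{tr}T-\frac{w\cdot Tw}{N^2}\Big)d\nu\le C\int(1+\rho^{Q-1})|\nabla\chi|\,d\nu<\infty .$$

The bracket is at least $\tau$, and at least $\varepsilon^2N^{-2}\operatorname{tr}T$. Also $T=0$ a.e. on $E$. Hence $\chi\tau/|w|$ is integrable, and

$$(10)\qquad\int_{|w|<\varepsilon}\chi\operatorname{tr}T\,d\nu=O(\varepsilon),\qquad\int_{|w|<\varepsilon}\chi\tau\,d\nu=o(\varepsilon).$$

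Apply Lemma 13 to a cutoff $\psi$ at scale $\varepsilon$. The field $\Xi$ is bounded, equals $\theta$ near 0, is supported in $\{|y|<\varepsilon\}$, and satisfies $|D\Xi|\le C/\varepsilon$. Expand the identity

$$\sum_j\int(\partial_j'+\partial_j)\big(\chi\,\Xi_j(w)\big)\,d\nu=0.$$

The term containing $D\Xi$ is at most $C\varepsilon^{-1}\int_{|w|<\varepsilon}|\chi|\operatorname{dist}(P,\mathfrak h)\,d\nu$. It tends to 0 by (9), (10) and the Cauchy–Schwarz inequality. Since $\partial_j'=\partial_j$ a.e. on $E$, we obtain in the limit

$$(11)\qquad\int_E\nabla\chi\,d\nu=0 .$$

Let $\zeta$ be a test function on $\Omega=\mathbb R^n\setminus\{u(p'),v(p)\}$. The set $E\cap u^{-1}(\operatorname{supp}\zeta)$ is compact in $Z\setminus\{p,p'\}$. So (11) applies to $\zeta\circ u$, cut off away from that set. Thus the measure $u_*(\nu|_E)$ has zero gradient on the connected set $\Omega$. Its support is bounded, because $u$ is bounded away from $p$ and $v$ is bounded near $p$. So it vanishes on $\Omega$. As the fibers of $u$ are null, $\nu(E)=0$. $\square$

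Next we study admissible pairs which are close to each other. The linearized equations are

$$(12)\qquad\nabla w=rI+\omega\in\mathfrak h,\qquad\int\big((Q-1)rI+\omega\big)\nabla\chi\,d\nu=0,$$

where $r$ is scalar, $\omega$ is skew, and $\chi$ runs over Lipschitz functions with compact support. We need a version of Rellich's theorem for varying charts. In the next two lemmas, derivatives integrated against $\nu_j$ are taken in the chart $u^j$.

**Lemma 15.** *Let $u^j\to u$ be a convergent sequence of charts and let $O\subset Y$ be open. Let $\phi_j$ be $W^{1,2}_{loc}$ functions such that $\sup|\phi_j|$ and $\int|\nabla\phi_j|^2d\nu_j$ are bounded on compact subsets of $O$. Then a subsequence converges locally in measure to some $\phi\in W^{1,2}_{loc}(O,\delta,\nu)$. Moreover, for every $\delta$-Lipschitz $\chi$ with compact support in $O$,*

$$\int\chi\,\partial_i\phi_j\,d\nu_j\to\int\chi\,\partial_i\phi\,d\nu,\qquad\int\partial_k\chi\,\partial_i\phi_j\,d\nu_j\to\int\partial_k\chi\,\partial_i\phi\,d\nu .$$

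*Proof.* After multiplying by cutoffs, we may assume that the $\phi_j$ have a common compact support. By the maximal function estimate, $\phi_j$ agrees with a bounded $CM$-Lipschitz function $\phi_j^M$ outside a set of measure $C/M^2$. The gradients $\nabla\phi_j^M$ are bounded in $L^2(\nu_j)$ independently of $M$. The function $\phi_j-\phi_j^M$ and its gradient are $O(1/M)$ in $L^1(\nu_j)$.

For fixed $M$, the $\phi_j^M$ subconverge to some $\phi^M$, locally uniformly and weakly in $W^{1,Q}_{loc}$. We have

$$\partial_i\phi_j^M\,\nu_j=\lambda_j^{Q-2}\langle d\phi_j^M,du_i^j\rangle\,\mu ,$$

and $du^j\to du$ strongly. So the first convergence holds for $\phi_j^M$. In particular the $\phi^M$ are locally bounded in $W^{1,2}$. Letting $M\to\infty$ gives $\phi$ and the first convergence.

Since $\lambda_j\to\lambda$ in $L^Q_{loc}$, it follows that $\lambda_j^{Q/2}\partial_i\phi_j\to\lambda^{Q/2}\partial_i\phi$ weakly in $L^2_{loc}(\mu)$. The functions $\lambda_j^{Q/2}\partial_k\chi$ converge in measure and are dominated by $\lambda_j^{Q/2-1}|d\chi|$, so they converge strongly in $L^2(\mu)$. This gives the second convergence. $\square$

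**Lemma 16.** *Let $(u^j,v^j)$ be admissible pairs with $u^j\to u$, and let $\varepsilon_j\to0$. Suppose that the maps $w^j=(v^j-u^j)/\varepsilon_j$ are defined and uniformly bounded on each compact subset of an open set $O$, for large $j$. Then a subsequence converges locally in measure to a solution $w$ of (12) on $O$. If $w=0$, the convergence is locally uniform.*

*Proof.* Let $\phi=(\pm w_i^j-t)_+$. Subtract the $Q$-Laplace equations of $v_i^j$ and $u_i^j$, and test against $\chi^Q\phi$ with $0\le\chi\le1$. Since $Q\ge2$ and $|\nabla u_i^j|=1$, Young's inequality gives

$$(13)\qquad\int\chi^Q\big(|\nabla\phi|^2+\varepsilon_j^{Q-2}|\nabla\phi|^Q\big)d\nu_j\le C\int\big(|\phi\nabla\chi|^2+\varepsilon_j^{Q-2}|\phi\nabla\chi|^Q\big)d\nu_j .$$

Taking $t$ very negative, we see that Lemma 15 applies to $w^j$. By (8) and Taylor's formula,

$$\operatorname{dist}(\nabla w^j,\mathfrak h)\le C\varepsilon_j|\nabla w^j|^2 ,$$

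so $\nabla w\in\mathfrak h$. Likewise,

$$\varepsilon_j^{-1}\big(|\nabla v_i^j|^{Q-2}\nabla v_i^j-e_i\big)=\nabla w_i^j+(Q-2)(\partial_iw_i^j)e_i+R_j .$$

By (13), the remainder $R_j$ locally tends to 0 in $L^1(\nu_j)$ and is bounded in $L^{Q/(Q-1)}(\nu_j)$. The measure $|\nabla\chi|^Q\nu_j=|d\chi|^Q\mu$ does not depend on $j$, so $\int R_j\cdot\nabla\chi\,d\nu_j\to0$. This gives (12).

Suppose that $w=0$. We use De Giorgi's iteration. Fix $t>0$ and a small ball $B$, and let $a_k$ be the $\nu_j$-measure of $\{\pm w_i^j>(2-2^{-k})t\}$ in $(1+2^{-k})B$. Inequality (13) and the Sobolev inequality give $a_{k+1}\le C^{k+1}a_k^\kappa$, with $\kappa>1$ and $C$ independent of $j$. For large $j$ the number $a_0$ is small, so $a_k\to0$. Hence $|w_i^j|\le2t$ on $B$. $\square$

**Lemma 17.** *Let $w$ solve (12) on a whole tangent $Y$. Suppose that $|w|\le e^h$, where $h$ is 1-Lipschitz and, for some $o\in Y$, $\inf_{B(o,L)}h=-L$ for all $L>0$. Then $w=0$.*

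*Proof.* Let $L\ge1$ and $N=(|w|^2+e^{-2L^2})^{1/2}$. Put $T=(rI+\omega)((Q-1)rI-\omega)$. For a unit vector $e$ we have $e\cdot Te=(Q-1)r^2+|\omega e|^2$. Since $n\ge2$ and $\omega$ is skew, $0\le2\,e\cdot Te\le\operatorname{tr}T$. Hence, for every $q>0$,

$$\operatorname{tr}T+(2q-2)\frac{w\cdot Tw}{N^2}\ge\min(q,1)\operatorname{tr}T\ge\min(q,1)|\nabla w|^2 .$$

Testing (12) against $\chi^2N^{2q-2}w$ therefore gives

$$(14)\qquad\int\chi^2|\nabla N^q|^2d\nu\le C(1+q)^2\int N^{2q}|\nabla\chi|^2d\nu .$$

The constant stays bounded as $q\to0$. Put $\phi_L=N^{1/L}$. Moser's iteration gives, with $C$ independent of $L$,

$$(15)\qquad\operatorname*{ess\,sup}_{B(o,L)}\phi_L^2\le CL^{-Q}\int_{B(o,2L)}\phi_L^2\,d\nu .$$

Divide the chart and the metric by $L$, normalize at $o$, and let $L\to\infty$. We have $\phi_L\le e^{h/L}+e^{-L}$. By (14) and Lemma 15, $\phi_L$ subconverges to a nonnegative function $\phi\in W^{1,2}_{loc}$ on a tangent, and $\operatorname{ess\,inf}\phi=0$.

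Apply Lemma 13 to $\psi(y)=(|y|^2+e^{-2L^2})^{1/(2L)}$. Then $\Xi(w)=\phi_L(\theta+O(1/L))$. Also $\sum_j\partial_j(\Xi_j(w))=0$, because $\nabla w\in\mathfrak h$. By (2), in the rescaled charts,

$$\int\chi\,\theta\cdot\nabla\phi_L\,d\nu_L=-\int\phi_L\,\theta\cdot\nabla\chi\,d\nu_L=O(1/L).$$

This holds for all unit vectors $\theta$ of $V$ and $V'$, so $\nabla\phi=0$. By the Poincaré inequality $\phi$ is constant, hence zero. Now (15) gives $|w|\le2^{-L}$ on $B(o,L)$ for arbitrarily large $L$. $\square$

**Proposition 18.** *There are constants $c,C>0$ with the following property. Let $(u,v)$ be admissible, and suppose that $w=v-u$ is defined and bounded by $c$ on a closed ball $\bar B(x_0,5)$ of the tangent of $u$. Then*

$$\sup_{B(x_0,2)}|w|\le C\sup_{B(x_0,1)}|w| .$$

*Proof.* Let $M_r=\sup_{B(x_0,r)}|w|$. Suppose that there is a sequence of examples with $M_5\to0$, $M_2>0$ and $M_1/M_2\to0$; we omit its index. Choose $k\to\infty$ so slowly that $kM_5\to0$ and $M_1<4^{-k}M_2$. Consider the increasing function

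$$\Phi(s)=(s/M_5)^{1/k}-(M_2/s)^{1/k},\qquad\Phi(0)=-\infty .$$

Let $x$ maximize $\Phi(|w|)-\delta(\cdot,x_0)$ on $\bar B(x_0,5)$, and put $s=|w(x)|$. The maximum is at least $-3$. It follows that $\delta(x,x_0)\le4$ and $(M_2/s)^{1/k}\le4$. In particular $s>M_1$, so $\delta(x,x_0)\ge1$.

Put $t=s\Phi'(s)$. Then $t\le5/k\to0$ and $s/t\le kM_5\to0$. Moreover, locally uniformly in $y\in\mathbb R$,

$$\frac{\Phi(se^y)-\Phi(s)}t\to y .$$

Divide both charts and the metric by $t$, and normalize at $x$. The functions $(\delta(\cdot,x_0)-\delta(x,x_0))/t$ subconverge to a function $h$ as in Lemma 17, because the spaces are geodesic. By the choice of $x$, we have $|w|/s\le e^{h+o(1)}$ on compact sets.

Apply Lemma 16 with $\varepsilon=s/t$. The limit of $w/s$ is zero by Lemma 17, so the convergence is locally uniform. This contradicts $|w(x)|/s=1$. $\square$

We finish with a "no small subgroups" argument in the style of Bochner and Montgomery. Suppose that $G$ is not discrete. Then it has nontrivial compact subgroups $K_j$ shrinking to the identity. The poles of the charts $u^0\circ\gamma$, $\gamma\in\Gamma$, are dense in $Z$. So we can choose such a chart $u^j$ whose pole is not fixed by $K_j$.

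Complete the poles to triples which stay in a compact set, and rescale accordingly. After subtracting constants and passing to a subsequence, $u^j\to u$, with base points $x_j\to x$. No pull-back is used here, so $K_j$ still shrinks to the identity.

For $k\in K_j$ put $w_k=u^j\circ k-u^j$, and let

$$\varepsilon_j=\max_{k\in K_j}\ \sup_{B(x_j,2)}|w_k| .$$

By Proposition 14, $\varepsilon_j>0$. The maps $w_k$ tend to 0 on $\bar B(x_j,5)$, uniformly in $k\in K_j$. Let $k_j$ realize the maximum. Proposition 18 gives

$$\sup_{B(x_j,1)}|w_{k_j}|\ge\varepsilon_j/C.$$

So, by Lemma 16, $w_{k_j}/\varepsilon_j$ subconverges locally in measure on $B(x,2)$ to a map $w\ne0$.

For each fixed integer $N$,

$$w_{k_j^N}=\sum_{i=0}^{N-1}w_{k_j}\circ k_j^i .$$

The maps $k_j^i$ tend to the identity, and they and their inverses are uniformly absolutely continuous by (B). Hence $w_{k_j^N}/\varepsilon_j\to Nw$ locally in measure. By the definition of $\varepsilon_j$, we get $|Nw|\le1$ for every $N$. This contradicts $w\ne0$.

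So $G$ is discrete, and section 4 contradicts the assumption $\mathcal Q\ne G$. Therefore $\mathcal Q=G$. Every quasi-isometry of $X$ has the same boundary map as an element of $G$, and is thus at bounded distance from it. Theorem 1 is proved. $\square$

*Proof of Corollary 3.* a) For real and complex hyperbolic spaces this is due to Tukia [21] and Chow [8]. In the other cases $\mathcal Q=G$. A group quasi-isometric to $\Gamma$ then acts on $Z$ through $G$, properly and cocompactly on triples. Hence it acts geometrically on $X$.

b) A locally compact group acting faithfully on a sphere is a Lie group ([18], [16]). So if $G$ is totally disconnected, it is discrete, and section 4 applies. $\square$
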